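\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\pcal}{\mathrm{cal}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}

\title{A Calabi inequality for flat fibrations over surfaces and\\
the rigidity of area-preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
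We study flat torus fibrations over surfaces with boundary whose holonomy
consists of area-preserving homeomorphisms. We attach a Calabi invariant to the
boundary monodromies. When the homological holonomy is Fuchsian, the sum of these
invariants is non-negative, and vanishes exactly when the holonomy is
semiconjugate to an affine action. It follows that an area-preserving continuous
action of a finitely generated non-elementary subgroup of $\SL_2(\Z)$, standard
on homology, is conjugate to an affine action as soon as its peripheral elements
are, one at a time. In particular, two area-preserving homeomorphisms whose
commutator is a linear map of trace less than $-2$ are both affine.
\end{abstract}

\section{Introduction}

We prove in this paper that certain flat fibrations over surfaces are determined
by their boundary monodromies, up to finitely many affine parameters, although
their structure group is a full group of homeomorphisms. The fibre is the torus
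$T=\R^2/\Z^2$ with the form $\omega=dx\wedge dy$. The structure group $\Hh$
consists of all homeomorphisms of $T$ that preserve orientation and area.

The starting point is Lalonde's paper \cite{La}. It attaches a field theory to
symplectic fibrations over surfaces and measures a monodromy by the least area of
a fibration of genus $g$ that it bounds. It also points to monodromies that are
not isotopic to the identity as a source of new phenomena. Flat fibrations are
the limiting case of zero area. Those of genus $g$ with one boundary component
are the ways of writing the monodromy as a product of $g$ commutators. The work
of Entov \cite{En} and of Lalonde--Teleman \cite{LT} concerns obstructions to
their existence. We will find an obstruction of a different kind, and determine
all the solutions when the monodromy is affine. Here is the simplest case; see
Theorem~\ref{thm:comm}.

\medskip
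\noindent{\bf Example}\quad
{\em Let $f,g\in\Hh$. If $fgf^{-1}g^{-1}$ is a linear automorphism $C$ of trace
less than $-2$, then $f$ and $g$ are affine.}

\medskip
Such commutators exist: for
$A=\left(\begin{smallmatrix}2&3\\3&5\end{smallmatrix}\right)$ and
$B=\left(\begin{smallmatrix}1&-1\\-1&2\end{smallmatrix}\right)$, the matrix
$C=[A,B]$ has trace $-34$. Neither hypothesis can be dropped. If $g$ is any
diffeomorphism $C^1$--close to this $B$, then $Cg$ is $C^1$--close to $ABA^{-1}$,
and structural stability gives a homeomorphism $f$ with $[f,g]=C$. So there is an
infinite-dimensional family of solutions when area is ignored. On the other hand,
take $A=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and
$B=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Their commutator
has trace $3$, and it does not change when $A$ is composed on the right with any
shear $(x,y)\mapsto(x+\varphi(y),y)$.

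For the general statement, let $\Gamma\subset\SL_2(\Z)$ be finitely generated and
non-elementary, ie not virtually cyclic. Call a homomorphism
$\rho\colon\Gamma\to\Hh$ a {\em realisation} if each $\rho(\gamma)$ acts on
$H_1(T;\Z)$ by $\gamma$. The quotient $\Gamma\backslash\HH$ of the upper half
plane has finitely many ends, which are cusps or funnels. A {\em peripheral
element} for an end is an element of infinite order that preserves a horodisc or
half plane lying over that end.

\begin{theorem}\label{thm:main}
Let $\rho$ be a realisation of $\Gamma$. Suppose that each end of
$\Gamma\backslash\HH$ has a peripheral element $c$ such that $\rho(c)$ is
conjugate in $\Hh$ to an affine map. Then there is $h\in\Hh$, homotopic to the
identity, such that $h\rho(\gamma)h^{-1}$ is affine for every $\gamma\in\Gamma$.
\end{theorem}

We assume no smoothness, no hyperbolicity and no closeness to the linear action.
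Hurder \cite{Hu} showed that the linear action of $\SL_2(\Z)$ has non-trivial
area-preserving deformations. The theorem says that a single element detects all
departures from affine actions: a realisation of $\SL_2(\Z)$ is conjugate in
$\Hh$ to an affine action if and only if the image of
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ is conjugate in $\Hh$
to an affine map.

Theorem~\ref{thm:main} comes from the equality case of an inequality. In
Section~\ref{se:invariant} we extend the Calabi invariant to every element of
$\Hh$ that is semiconjugate to its affine part; this includes every element
homotopic to a hyperbolic automorphism. In Section~\ref{se:rigidity} we prove that
the boundary monodromies of a realisation satisfy
$$\sum_j\Cal(\rho(c_j))\ge0$$
whenever these invariants are defined, and that this sum bounds the failure of
$\rho$ to be semiconjugate to an affine action (Theorem~\ref{thm:ineq}).

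The closest models are the rigidity theorems for surface groups of maximal Euler
number, due to Goldman for $\mathrm{PSL}_2(\R)$ and to Matsumoto \cite{Ma} for the
circle, and the theory of maximal representations \cite{BILW,BIW}, from which we
take the use of positive triples of Lagrangians. Semiconjugacies to linear models
go back to Franks \cite{Fr} for one map, and to Margulis--Qian \cite{MQ} and
Brown--Rodriguez Hertz--Wang \cite{BRW} for lattices of higher rank. Our groups
are virtually free, so the latter methods do not apply. The linearisation
theorems of Cawley \cite{Ca} and Brown--Shi \cite{BS} concern differentiable
hyperbolic actions.

The one deep ingredient comes from Floer theory: the Calabi homomorphism of the
disc extends to homeomorphisms, by a theorem of Cristofaro-Gardiner, Humili\`ere,
Mak, Seyfaddini and Smith \cite{CHMSS}. We deduce from it that a certain area
cocycle on $\Hh$ is a coboundary (Theorem~\ref{thm:kappa}). This is a $C^0$
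counterpart of the fact that the square of the coupling form of a smooth flat
surface fibration vanishes. Compare Hurder--Mitsumatsu \cite{HM}, and
\cite[Section 4]{Sk} for commuting diffeomorphisms of the torus.

The last section treats products of $g$ commutators. All our results are confined
to torus fibres; they do not decide whether commutator length is unbounded on the
Hamiltonian group of every closed symplectic manifold.

\section{A Calabi invariant for monodromies}\label{se:invariant}

\subsection{Definition of the objects}

Let $\mu$ denote Lebesgue measure, and let $\Aff\subset\Hh$ be the group of affine
maps. A lift of $f\in\Hh$ to $\R^2$ has the form
$$z\longmapsto A_fz+t+c_f(z),$$
where $A_f\in\SL_2(\Z)$, $t\in\R^2$, and $c_f\colon T\to\R^2$ is continuous with
mean zero. The {\em affine part} of $f$ is the map $\bar f(z)=A_fz+t$ of $T$.
Since $\Hh$ preserves $\mu$, the map $f\mapsto\bar f$ is a homomorphism
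$\Hh\to\Aff$. Denote its kernel by $\Hh_0$. We always lift $f\in\Hh_0$ by
$\id+c_f$; these lifts respect composition.

Let $\Bb$ be the space of continuous maps $b\colon T\to\R^2$ with mean zero. We
identify $b$ with the map $h=\id+b\colon T\to T$, which determines it. In this way
$\Hh_0\subset\Bb$. The group $\Hh$ acts on $\Bb$ by
$$f\cdot h=\bar f\circ h\circ f^{-1},\qquad\text{ie}\qquad
f\cdot b=(A_fb-c_f)\circ f^{-1}.$$
This action is affine and preserves $\Hh_0$. A fixed point of $f$ is a
semiconjugacy from $f$ to $\bar f$, and a fixed point in $\Hh_0$ is an
area-preserving conjugacy.

\begin{definition}
An element of $\Hh$ is {\em admissible} if it has a fixed point in $\Bb$.
\end{definition}

\begin{lemma}\label{le:fixed}
Let $f\in\Hh$.
\begin{enumerate}
\item[(1)] If $A_f$ is hyperbolic, then $f$ has a unique fixed point $b\in\Bb$, and
$\|b\|_\infty\le K\|c_f\|_\infty$ with $K$ depending only on $A_f$.
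\item[(2)] If a non-trivial power of $f$ is admissible, so is $f$.
\item[(3)] If $f$ is conjugate in $\Hh$ to an affine map, it has a fixed point in
$\Hh_0$. If moreover $A_f$ has infinite order, all its fixed points lie in $\Hh_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is Franks' argument. The equation is $b\circ f=A_fb-c_f$. On each
eigenline of $A_f$ it has a unique continuous solution, given by a geometric
series. Integrating gives $(A_f-1)\int b\,d\mu=0$, so $b\in\Bb$.

(2) Take the barycentre of a finite orbit.

(3) Since $\Hh_0$ is invariant, we may assume that $f$ is affine. Then $\id$ is
fixed, and if $A_f$ is hyperbolic there is no other fixed point. If $A_f$ is
parabolic, replace $f$ by $f^2$ and choose an oriented basis of $\Z^2$ in which
$A_f=\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$, $k\ne0$. A fixed
point $b=(b_1,b_2)$ satisfies $b_2\circ f=b_2$ and $b_1\circ f^N=b_1+Nkb_2$. As
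$b_1$ is bounded, $b_2=0$ and $b_1$ is invariant. The moduli of the Fourier
coefficients of $b_1$ are therefore constant on the sets
$\{(r,s+Nkr):N\in\Z\}$, which are infinite when $r\neq0$. Hence $b_1$ depends only
on $y$, and $\id+b$ is an area-preserving shear.
\end{proof}

For points of $\R^2$, write
$[z_1,\ldots,z_r]=\frac12\sum_{i\in\Z/r}\omega(z_i,z_{i+1})$ for the signed area of
the closed polygon through them. For points of $\Bb$, put
$$[b_1,\ldots,b_r]=\int_T[b_1(z),\ldots,b_r(z)]\,d\mu(z).$$
This number is invariant under $\Hh$. It is a sum over the edges of an
antisymmetric function of their endpoints, so opposite edges cancel when polygons
are added. For instance
\begin{equation}\label{eq:tetra}
[p,q,q']+[p,q',q'']-[p,q,q'']=[q,q',q''].
\end{equation}

\subsection{The area cocycle}

For $f,g\in\Hh_0$ set
$$a(f,g)=\int_T[z,gz,fgz]\,d\mu(z).$$
We will show that $a$ is a coboundary. Call an area-preserving homeomorphism of a
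surface {\em local} if it is supported in the interior of a smoothly embedded
closed disc. Let $Y=(\R/\Z)\times\R$. Let $\Yy$ be the group of area-preserving
homeomorphisms of $Y$ with compact support in $\{y>0\}$ that have a lift to $\R^2$
equal to the identity for $|y|$ large; we always use that lift. A {\em twist} is an
element $(x,y)\mapsto(x+v(y),y)$ of $\Yy$ with $v\in C_c^\infty(0,\infty)$. We
need two known results.

\begin{enumerate}
\item[(F)] (Fathi \cite{Fa})\quad The kernel of the mass flow homomorphism is
generated by local homeomorphisms. For the torus this kernel is $\Hh_0$. For $\Yy$
it consists of the $F$ with $\int_Y(x\circ F-x)\,d\mu=0$. In particular $\Yy$ is
generated by local homeomorphisms and twists.
\item[(C)] (\cite{CHMSS})\quad The Calabi homomorphism extends to a real-valued
homomorphism on the group of all compactly supported area-preserving
homeomorphisms of the open disc.
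\end{enumerate}

Our convention is that the time-one map of a compactly supported Hamiltonian
$H_t$, with $\iota_{X_t}\omega=dH_t$, has Calabi invariant
$\int_0^1\!\int H_t\,\omega\,dt$.

Let $G$ be the group of compactly supported area-preserving homeomorphisms of the
plane. Any finite subset of $G$ is supported in a disc, so by (C) the Calabi
invariant vanishes on every smooth element of $[G,G]$. It therefore defines a
homomorphism on a subgroup of $G/[G,G]$. Since $\R$ is divisible, it extends to a
homomorphism
$$\pcal\colon G\to\R,$$
which we fix once and for all. For a local homeomorphism $\theta$ of $T$ or $Y$, we
define $\pcal(\theta)$ by means of a smooth symplectic embedding of its disc in the
plane. The choice does not matter, because two such embeddings differ on the
support of $\theta$ by an element of $G$.

Let $\lambda$ be a primitive of $\omega$ on $\R^2$. For $F\in G$ put
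\begin{equation}\label{eq:m}
m(F)=\int\Big(\int_{z}^{Fz}\lambda\Big)\,d\mu(z),
\end{equation}
the inner integral being taken along the straight segment. Adding $dS$ to
$\lambda$ changes $m(F)$ by $\int(S\circ F-S)\,d\mu=0$. So $m$ does not depend on
$\lambda$, and is invariant under conjugation by affine symplectic maps. Also
$m(F^{-1})=-m(F)$. For a local homeomorphism $\theta$ of $T$ or $Y$, we define
$m(\theta)$ by lifting its disc to the plane, and we set
\begin{equation}\label{eq:local}
\kappa(\theta)=\pcal(\theta)-m(\theta).
\end{equation}

Here is the main result of this section.

\begin{theorem}\label{thm:kappa}
Formula \eqref{eq:local} extends to a function $\kappa\colon\Hh_0\to\R$, invariant
under conjugation by $\Aff$, such that
$$\kappa(fg)=\kappa(f)+\kappa(g)+a(f,g).$$
\end{theorem}

We first treat the cylinder. Let $\tau(x,y)=(x,y+1)$, and let $a_Y$ be defined like
$a$, with the integral taken over $Y$.

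\begin{lemma}\label{le:cylinder}
Formula \eqref{eq:local} extends to a function $\kappa_Y\colon\Yy\to\R$ such that
$$\kappa_Y(FF')=\kappa_Y(F)+\kappa_Y(F')+a_Y(F,F'),\qquad
\kappa_Y(\tau F\tau^{-1})=\kappa_Y(F).$$
\end{lemma}

\begin{proof}
Identify $\{y>0\}\subset Y$ symplectically with the punctured plane, so that
$y=\pi r^2$. This embeds $\Yy$ in $G$ and defines $\pcal$ on $\Yy$. Define $m$ on
$\Yy$ by \eqref{eq:m}, in the flat coordinates $(x,y)$, with $\lambda=-y\,dx$ and
with the outer integral over $Y$. Put $\kappa_Y=\pcal-m$. This agrees with
\eqref{eq:local} on local homeomorphisms. Stokes' formula on the triangle
$(z,F'z,FF'z)$ and the invariance of $\mu$ give
$$m(F')+m(F)-m(FF')=a_Y(F,F'),$$
which proves the first identity.

Since $a_Y$ is invariant under translation,
$F\mapsto\kappa_Y(\tau F\tau^{-1})-\kappa_Y(F)$ is a homomorphism. It vanishes on
local homeomorphisms. In the plane, the twist defined by $v$ is generated by the
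compactly supported Hamiltonian $H(y)=-\int_y^\infty v$, so that
$$\pcal=\int_0^\infty H\,dy=-\int_0^\infty y\,v(y)\,dy=m.$$
Thus $\kappa_Y$ vanishes on all twists, and so does our homomorphism. By (F) it is
zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
For a word $w=(\theta_1,\ldots,\theta_r)$ in local homeomorphisms of $T$, put
$$K(w)=\sum_i\kappa(\theta_i)+
\int_T[z,\ \theta_rz,\ \theta_{r-1}\theta_rz,\ \ldots,\ \theta_1\cdots\theta_rz]\,d\mu(z).$$
If $w$ and $w'$ have products $f$ and $f'$, then
$$K(ww')=K(w)+K(w')+a(f,f'),\qquad K(w^{-1})=-K(w).$$
Moreover $K$ is invariant under conjugation by $\Aff$, and $a(f^{-1},f)=0$. By (F),
it is therefore enough to prove that $K(w)=0$ whenever
$\theta_1\cdots\theta_r=\id$.

Take such a word. Lift the disc of each $\theta_i$ to $Y$, and let $\theta_{i,0}$ be
the corresponding local homeomorphism of $Y$. For fixed $i$, the maps
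$\theta_{i,k}=\tau^k\theta_{i,0}\tau^{-k}$ have disjoint supports. For $J\subset\Z$
define
$$W^J=\Big(\prod_{k\in J}\theta_{1,k}\Big)\cdots\Big(\prod_{k\in J}\theta_{r,k}\Big).$$
Then $W^{\Z}$ is the identity, and so is its lift to $\R^2$. Choose $R$ so large that
the $\theta_{i,0}$ are supported in $\{|y|\le R\}$, and that the successive images
of a point of height $y$ under the $r$ factors of $W^J$ depend only on
$J\cap[y-R,y+R]$.

The half-infinite truncations $U=W^{[0,\infty)}$ and $U'=W^{(-\infty,0)}$, as well
as their lifts, are then the identity outside $\{|y|\le R\}$. Fix an integer $M>R$.
For integers $N>M+2R$ we have
$$W^{[M,N)}=(\tau^MU\tau^{-M})(\tau^NU'\tau^{-N}).$$
The two factors belong to $\Yy$ and have disjoint supports, so $a_Y$ vanishes on
them. By Lemma~\ref{le:cylinder}, $\kappa_Y(W^{[M,N)})$ does not depend on $N$.

Now expand $W^{[M,N)}$ into its local factors instead. The first identity of
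Lemma~\ref{le:cylinder} shows that $\kappa_Y(W^{[M,N)})$ is the sum of
$(N-M)\sum_i\kappa(\theta_i)$ and of the integral over $Y$ of the area of the
polygon of successive images of $z$. This area is bounded independently of $N$. It
vanishes for $y\notin[M-R,N+R]$, and it equals the integrand in $K(w)$ for
$M+R<y<N-R$. Hence
$$\kappa_Y(W^{[M,N)})=N\,K(w)+O(1)$$
as $N\to\infty$, and $K(w)=0$.
\end{proof}

\subsection{Definition of the invariant}

For $q,q'\in\Hh_0$, put $k(q,q')=\kappa(q\circ q'^{-1})$. This function is
antisymmetric. It is invariant under the action of $\Hh$, since $f$ replaces
$q\circ q'^{-1}$ by its conjugate under $\bar f$. The change of variable
$z\mapsto q''z$ gives $a(qq'^{-1},q'q''^{-1})=[q'',q',q]$, so
Theorem~\ref{thm:kappa} reads
\begin{equation}\label{eq:k}
k(q,q')+k(q',q'')+k(q'',q)=[q,q',q''].
\end{equation}
Thus the area of any polygon with vertices in $\Hh_0$ is the sum of the values of
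$k$ on its edges. For $p\in\Bb$ set
$$j_p(q,q')=k(q,q')-[p,q,q'].$$
By \eqref{eq:tetra} and \eqref{eq:k},
\begin{equation}\label{eq:j}
j_p(q,q')+j_p(q',q'')=j_p(q,q''),\qquad j_{f\cdot p}(f\cdot q,f\cdot q')=j_p(q,q').
\end{equation}

\begin{definition}
Let $f\in\Hh$ be admissible. Its {\em Calabi invariant} is
$$\Cal(f)=j_p(q,f\cdot q),$$
where $p\in\Bb$ is a fixed point of $f$ and $q\in\Hh_0$.
\end{definition}

\begin{prop}\label{prop:cal}
The number $\Cal(f)$ does not depend on $p$ or $q$. Moreover:
\begin{enumerate}
\item[(1)] $\Cal$ is invariant under conjugation in $\Hh$, and is a homomorphism on
the stabiliser of each point of $\Bb$;
\item[(2)] $\Cal(f)=0$ if a non-trivial power of $f$ is conjugate in $\Hh$ to an
affine map;
\item[(3)] a local homeomorphism $\theta$ is admissible, and
$\Cal(\theta)=\pcal(\theta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Independence of $q$ follows from \eqref{eq:j}. If $p'$ is another fixed point,
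\eqref{eq:tetra} gives
$$j_p(q,f\cdot q)-j_{p'}(q,f\cdot q)=[p,p',q]-[p,p',f\cdot q],$$
which vanishes by invariance of area. Part (1) follows from \eqref{eq:j}. For (2),
Lemma~\ref{le:fixed} shows that $f$ is admissible and that a power of it fixes some
$q\in\Hh_0$. That power has invariant zero, and we apply (1).

For (3), choose $p\in\Bb$ such that $z+p(z)$ is a constant $z_0$ on a lift of the
disc of $\theta$. Then $\theta\cdot p=p$ and $\theta\cdot\id=\theta^{-1}$. Taking
$\lambda=\frac12\omega(z-z_0,dz)$ in \eqref{eq:m} gives
$[p,\id,\theta^{-1}]=m(\theta^{-1})=-m(\theta)$. Hence
$\Cal(\theta)=\kappa(\theta)+m(\theta)=\pcal(\theta)$.
\end{proof}

\noindent{\bf Remark}\quad
On homeomorphisms, $\Cal$ depends on the chosen extension $\pcal$. The sum over the
boundary of a realisation does not, by Proposition~\ref{prop:hexagons} below.

\section{How positivity implies rigidity}\label{se:rigidity}

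Assume for the moment that $\Gamma$ is torsion free, so that it acts freely on
$\HH$. Let $\Sigma$ be the compact surface obtained from $\Gamma\backslash\HH$ by
removing the funnels and small horocyclic neighbourhoods of the cusps. It has
non-empty boundary and negative Euler characteristic. We give it the complex
orientation, and denote by $\widetilde\Sigma\subset\HH$ its universal cover. For each
boundary component of $\Sigma$, choose a lift $\ell_j$. Let $c_j\in\Gamma$ be the
generator of its stabiliser that translates $\ell_j$ in the direction of the
boundary orientation.

\begin{theorem}\label{thm:ineq}
Let $\rho$ be a realisation of $\Gamma$ such that the $\rho(c_j)$ are admissible;
this is automatic when there are no cusps. Then
$$\sum_j\Cal(\rho(c_j))\ge0,$$
with equality if and only if $\rho(\Gamma)$ has a fixed point in $\Bb$.

More precisely, for each finite set $S\subset\Gamma$ there is a constant $K$,
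independent of $\rho$, such that some $b\in\Bb$ satisfies
\begin{equation}\label{eq:stable}
\|\rho(s)\cdot b-b\|^2_{L^2(\mu)}\le K\sum_j\Cal(\rho(c_j))
\qquad\text{for all }s\in S.
\end{equation}
\end{theorem}

The proof takes the next two subsections. In the first we write the sum as the
total area of finitely many triangles in $\Bb$. In the second we show that these
areas are non-negative, and deduce Theorem~\ref{thm:main}.

\subsection{Cutting the base into hexagons}

Identify the line $\R(x,y)\subset\R^2$ with the point $x/y$ of $\partial\HH$. This
identification is $\SL_2(\R)$--equivariant. Each boundary component $\ell$ of
$\widetilde\Sigma$ is a geodesic or a horocycle. Let $L_\ell\subset\R^2$ be the line
that corresponds to its forward endpoint. Then $L_{\gamma\ell}=\gamma L_\ell$, and
distinct components give distinct lines because $\Gamma$ is discrete.

Since the $\rho(c_j)$ are admissible, we can choose points $p_\ell\in\Bb$ with
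$p_{\gamma\ell}=\rho(\gamma)\cdot p_\ell$. Consider the affine subspaces
$$\Ll_\ell=p_\ell+\{b\in\Bb: b(T)\subset L_\ell\}.$$
They are permuted equivariantly by $\Gamma$, and a triangle contained in one of them
has zero area. For $\ell\ne\ell'$ we have $\R^2=L_\ell\oplus L_{\ell'}$, so $\Ll_\ell$
and $\Ll_{\ell'}$ meet in exactly one point $b_{\ell\ell'}$. These points are
permuted equivariantly too.

Cut $\Sigma$ along disjoint essential arcs into hexagons whose sides are
alternately arcs and boundary segments, and lift this decomposition to
$\widetilde\Sigma$. The oriented boundary of a lifted hexagon $P$ meets three
distinct boundary components. We label them $1,2,3$ in the order in which they are
met, and put
$$\Delta(P)=[b_{12},b_{23},b_{31}].$$
This depends only on the image of $P$ in $\Sigma$.

\begin{prop}\label{prop:hexagons}
$\displaystyle\sum_j\Cal(\rho(c_j))=\sum_{P\subset\Sigma}\Delta(P).$
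\end{prop}

\begin{proof}
The group $\Gamma$ acts freely on the vertices of the lifted decomposition, so we
can assign to them points of $\Hh_0$ equivariantly. In a hexagon $P$, let $q_i^-$ and
$q_i^+$ be the points assigned to the beginning and to the end of its $i$th boundary
segment, $i\in\Z/3$. Cancelling opposite edges gives
\begin{multline*}
[q_1^-,q_1^+,q_2^-,q_2^+,q_3^-,q_3^+]
=\sum_i[p_i,q_i^-,q_i^+]+\sum_i[p_i,q_i^+,q_{i+1}^-,p_{i+1},b_{i,i+1}]\\
+[p_1,b_{12},p_2,b_{23},p_3,b_{31}].
\end{multline*}
The last term is $\Delta(P)$, because $b_{i-1,i}$, $p_i$ and $b_{i,i+1}$ all lie in
$\Ll_i$. By \eqref{eq:k}, the left-hand side is the sum of the values of $k$ on its
six edges. Therefore
$$\Delta(P)=\sum_ij_{p_i}(q_i^-,q_i^+)
+\sum_i\Big(k(q_i^+,q_{i+1}^-)-[p_i,q_i^+,q_{i+1}^-,p_{i+1},b_{i,i+1}]\Big).$$
Each term of the second sum depends only on the corresponding oriented arc. It is
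invariant under $\Gamma$, and it changes sign when the arc is reversed. These terms
cancel when we sum over the hexagons of $\Sigma$.

The remaining terms are also invariant under $\Gamma$. The segments of the $j$th
boundary component lift to consecutive segments of $\ell_j$, running from some
vertex to its image under $c_j$. If $q$ is the point assigned to that vertex,
\eqref{eq:j} shows that their terms add up to
$j_{p_{\ell_j}}(q,\rho(c_j)\cdot q)=\Cal(\rho(c_j))$.
\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{le:positive}
For each lifted hexagon $P$ there is $c_P>0$, independent of $\rho$, such that
$$\Delta(P)\ge c_P\sum_i\|b_{i,i+1}-b_{i-1,i}\|^2_{L^2(\mu)}.$$
\end{lemma}

\begin{proof}
The side $v_i=b_{i,i+1}-b_{i-1,i}$ takes its values in $L_i$. We have
$v_1+v_2+v_3=0$ and
$$\Delta(P)=\frac12\int_T\omega(v_1,v_2)\,d\mu.$$
The triples in $L_1\times L_2\times L_3$ with sum zero form a one-dimensional space.
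It is enough to show that $\omega(v_1,v_2)$ is positive on its non-zero elements.

The three boundary components met by $P$ cut off disjoint half planes or horodiscs
from $\HH$. Their forward endpoints therefore occur on $\partial\HH$ in the same
cyclic order as along $\partial P$, that is, in positive order. The group
$\SL_2(\R)$ is transitive on positively ordered triples, so we may take the
endpoints to be $\infty,-1,0$. The space is then spanned by $v_1=(1,0)$,
$v_2=(-1,1)$, $v_3=(0,-1)$, and $\omega(v_1,v_2)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Let $E=\sum_j\Cal(\rho(c_j))$. By Proposition~\ref{prop:hexagons} and
Lemma~\ref{le:positive}, we have $0\le\Delta(P)\le E$ for every lifted hexagon $P$.

Fix a lifted arc, joining $\ell$ to $\ell'$, and put $b=b_{\ell\ell'}$. For
$s\in\Gamma$, join this arc to its image under $s$ by a finite chain of adjacent
hexagons. Then $\rho(s)\cdot b-b=b_{s\ell,s\ell'}-b_{\ell\ell'}$ is a signed sum of
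sides of the corresponding triangles. The chain does not depend on $\rho$, so
Lemma~\ref{le:positive} gives \eqref{eq:stable}.

If $E=0$, then for every $s\in\Gamma$ the continuous function $\rho(s)\cdot b-b$
vanishes almost everywhere, hence everywhere. Conversely, if $\rho(\Gamma)$ has a
fixed point, then $\Cal\circ\rho$ is a homomorphism by Proposition~\ref{prop:cal}.
Since $\sum_jc_j=0$ in $H_1(\Gamma;\Z)$, we get $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We now allow $\Gamma$ to have torsion. The subgroup $\Gamma_0$ of matrices congruent
to the identity modulo $3$ is normal, torsion free and of finite index. Let $c_j$ be
its boundary elements. The stabiliser in $\Gamma$ of a horodisc or half plane over an
end is virtually cyclic. So each $c_j$ has a non-trivial power that is conjugate in
$\Gamma$ to a power of one of the given peripheral elements. A non-trivial power of
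$\rho(c_j)$ is thus conjugate in $\Hh$ to an affine map.

By Lemma~\ref{le:fixed} and Proposition~\ref{prop:cal}, each $\rho(c_j)$ is
admissible with $\Cal(\rho(c_j))=0$. Theorem~\ref{thm:ineq} gives a fixed point
$h\in\Bb$ of $\rho(\Gamma_0)$. It is unique, since $\Gamma_0$ contains a hyperbolic
matrix. As $\Gamma_0$ is normal, $h$ is fixed by all of $\rho(\Gamma)$. Finally,
Lemma~\ref{le:fixed}(3), applied to a power of $\rho(c_1)$, shows that $h\in\Hh_0$.
Hence $h\rho(\gamma)h^{-1}=\overline{\rho(\gamma)}$ for all $\gamma\in\Gamma$.
\end{proof}

\section{Higher-genus commutators}

We return to the setting of the last section of \cite{La}. Let $\Sigma_{g,1}$ be the
oriented surface of genus $g\ge1$ with one boundary component. An expression
$C=\prod_{i=1}^g[A_i,B_i]$ in $\SL_2(\Z)$ is a representation of
$\pi_1(\Sigma_{g,1})$ that sends the oriented boundary to $C$.

\begin{definition}
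A hyperbolic matrix $C\in\SL_2(\Z)$ {\em bounds in genus $g$} if one such
representation is the holonomy of a complete hyperbolic metric on the interior of
$\Sigma_{g,1}$. We put $\varepsilon=1$ if its developing map preserves orientation,
and $\varepsilon=-1$ otherwise.
\end{definition}

By a classical theorem of Fricke (see \cite{Go}), any pair $A,B\in\SL_2(\R)$ with
$\operatorname{tr}[A,B]<-2$ is the holonomy of such a metric on $\Sigma_{1,1}$. So
every commutator $C$ in $\SL_2(\Z)$ of trace less than $-2$ bounds in genus one.
Moreover $C^{2g-1}$ bounds in genus $g$, since $\Sigma_{g,1}$ covers $\Sigma_{1,1}$
with degree $2g-1$. The Example of the introduction is therefore the case $g=1$ of
part (2) below.

\begin{theorem}\label{thm:comm}
Suppose that $C$ bounds in genus $g$.
\begin{enumerate}
\item[(1)] If $f=\prod_{i=1}^g[f_i,f_i']$ with $f_i,f'_i\in\Hh$, and $A_f=C$, then
$\varepsilon\,\Cal(f)\ge0$.
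\item[(2)] If in addition $f$ is affine, then all the $f_i$ and $f_i'$ are affine.
\item[(3)] There is $K=K(C)$ with the following property. If $\theta\in\Hh$ is
supported in an open round disc of diameter $\delta<1/2$ and
$\varepsilon\,\pcal(\theta)<-K\delta^4$, then $\theta\circ C$ is not a product of
$g$ commutators in $\Hh$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the following facts from Burger--Iozzi--Wienhard \cite{BIW} about the Toledo
invariant of a representation into $\mathrm{PSL}_2(\R)$ of a compact surface,
possibly with boundary. It is additive under gluing and changes sign with the
orientation. For a closed surface it is the Euler number. Its absolute value is at
most $|\chi|$, with equality exactly for holonomies of complete hyperbolic metrics
on the interior; its sign then records the orientation.

The linear parts of the $f_i,f_i'$ define a second representation of
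$\pi_1(\Sigma_{g,1})$ with boundary value $C$. Glue it to the given one, with the
opposite orientation. We obtain a representation of a closed surface group into
$\SL_2(\Z)$, whose Euler number is zero because $H^2(\SL_2(\Z);\R)=0$. The two Toledo
invariants are therefore equal. So the linear parts of the $f_i,f_i'$ freely
generate a group $\Gamma$ whose surface $\Sigma$ has a single boundary element,
namely $C^\varepsilon$. The $f_i,f_i'$ define a realisation of $\Gamma$, and (1)
follows from Theorem~\ref{thm:ineq}.

If $f$ is affine, then $\Cal(f)=0$, so the realisation has a fixed point in $\Bb$. By
Lemma~\ref{le:fixed}(1), the only fixed point of $f$ is $\id$. An element of $\Hh$
that fixes $\id$ equals its affine part, which proves (2).

For (3), let $f=\theta\circ C$, with fixed point $p$. Then $f\cdot\id=\theta^{-1}$, so
$$\Cal(f)=\pcal(\theta)-m(\theta)-[p,\id,\theta^{-1}].$$
The displacement of $\theta$ is at most $\delta$ and is supported on a set of area at
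most $\delta^2$. By Lemma~\ref{le:fixed}(1), $\|p\|_\infty=O(\delta)$. Using the
primitive $\lambda$ centred on the disc, we see that the last two terms are both
$O(\delta^4)$, with constants depending only on $C$. Now apply (1).
\end{proof}

The hypothesis of (3) is met by the time-one map of a smooth bump function of
suitable sign and of height $O(\delta^2)$. So $C$ is a product of $g$ commutators,
but it has Hamiltonian perturbations, arbitrarily small in both the Hofer and the
$C^0$ metrics, that are not, even when homeomorphisms are allowed.

Lemma~\ref{le:positive} uses only the action of $\Gamma$ on the plane, which is also
available for the affine group of a translation surface. This suggests the following
statement, which we have not proved.

\begin{conj}
Let $\phi_i,\phi_i'$, $1\le i\le g$, be affine automorphisms of a closed translation
surface of genus at least two, whose derivatives define the holonomy of a hyperbolic
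metric on $\Sigma_{g,1}$ with geodesic boundary. Let $f_i,f_i'$ be obtained from them
by composing with area-preserving homeomorphisms that are isotopic to the identity
and have zero mass flow. If $\prod[f_i,f_i']=\prod[\phi_i,\phi_i']$, then
$f_i=\phi_i$ and $f_i'=\phi_i'$ for all $i$.
\end{conj}

\end{document}
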